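\documentclass{article}
\usepackage{amssymb,amsmath,titlesec}

\titleformat{\section}[block]{\scshape\large\filcenter}{\S\thesection.}{.5em}{}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{.5em}{}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
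\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\title{\sffamily RATIONALITY OF THE MODULI OF HEXAGONAL CURVES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the Hurwitz space of simply branched covers of degree six of a
fixed projective line is rational in every genus $g\geq 26$, and that the
moduli space of hexagonal curves is rational in every even genus $g\geq 116$.
Section 2 studies $E_8$-bundles on a line that are equivariant under the
icosahedral group. By a theorem of Borovik, the general member of one family
of such bundles has automorphism group $S_6$; we show that it degenerates along
a single divisor, whose monodromy is a transposition. In section 3, this is
used to identify a general sextic cover with a configuration of rational curves
in affine Grassmannians. Section 4 contains the main results. They depend on
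splitting a twisted form of $E_8$ and, in even genus, a conic.
\end{abstract}

\section{Background \& Overview}

We work over $\CC$ unless another field is named.

Let $H_{d,g}$ be the Hurwitz space of connected, simply branched covers of
degree $d$ and genus $g$ of a fixed projective line. It is an irreducible
variety of dimension $2g+2d-2$.~\cite{Fulton} For large $g$, its quotient by
$\PGL_2$ is birational to the locus $M^1_{g,d}\subset M_g$ of $d$-gonal curves.
It is a classical problem to decide which of these spaces are unirational, and
which are rational.

For $d\leq 5$, unirationality goes back to Petri and B.~Segre; see \cite{AC}.
Rationality is more delicate. It was proved for hyperelliptic curves by Katsylo
and Bogomolov \cite{Katsylo,BK}, and for trigonal curves by Shepherd-Barron and
Ma \cite{SB,Ma3}. For tetragonal curves, it was proved in genus $7$ by
B\"ohning, von Bothmer and Casnati \cite{BBC}, and in half of all genera by Ma
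\cite{Ma4}. For $d=6$, Gei\ss\ proved unirationality when $5\leq g\leq 28$ and
in seven further genera, the largest being $45$.~\cite{Geiss} Schreyer and
Tanturri asked whether the genera for which $H_{6,g}$ is unirational are
bounded.~\cite[\S1]{ST} We know of no earlier rationality theorem for hexagonal
curves of large genus.

The main results of this article are
\begin{equation}\label{main1}
H_{6,g}\ \text{\emph{is rational for every} }g\geq 26,
\end{equation}
\begin{equation}\label{main2}
H_{6,g}/\PGL_2\ \text{\emph{and}}\ M^1_{g,6}\
\text{\emph{are rational for every even} }g\geq 116.
\end{equation}
In particular, the question of Schreyer and Tanturri has a negative answer. In
the genera not covered by (\ref{main2}), and notably in odd genus, we do not
decide whether $M^1_{g,6}$ is rational (\S\ref{sec.odd}).

To explain the method, recall why the degrees $d=3,4,5$ are accessible. In each
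of them, a reductive group acts on a vector space with a dense orbit whose
stabilizer is $S_d$, and a cover of $\PP^1$ is a map to the quotient stack.
These representations occur in the Lie algebras of types $G_2$, $F_4$ and
$E_8$.~\cite{WY,Bhargava} For $d=6$ we use a different stack. Borovik found a
copy of $A_5$ in $E_8$ whose centralizer is $S_6$ (\S\ref{sec.Borovik}). Let
$A_5$ act on a projective line $C$ as the icosahedral group. The equivariant
$E_8$-bundles on $C$ form a smooth stack, and one of its components $\cP$ has
$BS_6$ as a dense open point. We show that $\cP$ has one point of codimension
one, and that the monodromy around it is a transposition
(\S\ref{sec.codim1}--\S\ref{sec.class}). A suitably general map
$\PP^1\rightarrow\cP$ therefore defines a simply branched sextic cover.

Such a map is an equivariant bundle on $\PP^1\times C$, which can also be read
along the other ruling. It is then described by finitely many points of $C$,
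each carrying a based rational curve in an affine Grassmannian.\footnote{Without
the group action, this point of view is due to Atiyah \cite{Atiyah}. The fact
that different points of $C$ contribute independently is the factorization
property used in \cite{BFG}.} We write down the simplest such curves
(\S\ref{sec.standard}). Placed along an orbit of $60$, $30$, $20$ or $12$
points of $C$, each contributes that many branch points or a multiple of it
(\S\ref{sec.tangent}, \S\ref{sec.covers}). The configurations with $m$ marked
orbits and $2g+10$ branch points form a variety $N$, and $N/S_6$ is birational
to $H_{6,g}$ (\S\ref{sec.birational}).

Two quotients stand between this description and rationality. The first is by
$S_6$. Let $N'$ be obtained from $N$ by forgetting the parametrizations of the
curves. We prove that every twisted form of $N'$ is rational, by showing that a
certain $E_8$-torsor is trivial (\S\ref{sec.split}--\S\ref{sec.twist}). It
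follows that $(N'/S_6)\times\Af^4$ is rational. The second quotient is by
$\PGL_2$, and a birational equivalence with $N/S_6$ that does not respect this
group says nothing about it. Here we use a feature that is invisible on the
covers: the curves at different orbits can be reparametrized independently. In
even genus, this gives a generically free birational action of
$\PGL_2\times\PGL_2$ on $H_{6,g}$, and hence two conics $Q_1,Q_2$ over the
quotient (\S\ref{sec.action}--\S\ref{sec.free}). The discriminant of the cover
forces $Q_1$ to be split (\S\ref{sec.conic}). The resulting birational
equivalences are collected in figure \ref{fig.plan}.

\begin{figure}[t]
\[
\begin{array}{rcccl}
H_{6,g}&\overset{\S\ref{sec.birational}}{\sim}&N/S_6
 &\overset{\S\ref{sec.proof1}}{\sim}&(N'/S_6)\times\Af^{2m}\\[8pt]
H_{6,g}/\PGL_2&\overset{\S\ref{sec.conic}}{\sim}&(Q_1\times Q_2)\times\Af^1
 &\overset{\S\ref{sec.proof2}}{\sim}&(N'/S_6)\times\Af^{2m-3}
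\end{array}
\]
\caption{Birational models of the Hurwitz space and, in even genus, of its
quotient.\label{fig.plan}}
\end{figure}

Throughout, $\sim$ denotes birational equivalence, and quotients of varieties
are understood up to $\sim$. We write $\Aff\subset\PGL_2$ for the stabilizer of
$\infty$. We use the no-name lemma in the following form: if a finite group $Z$
acts faithfully on an irreducible variety $X$ and linearly on $V$, then
$(X\times\PP V)/Z\sim(X/Z)\times\PP V$.

\section{Equivariant $E_8$-Bundles}

This section introduces the stack $\cP$ and describes it in codimension one.

\subsection{}\label{sec.Borovik}
Let $G$ be the simple group of type $E_8$ and $\fg$ its Lie algebra. Since $G$
is simply connected, centralizers of semisimple elements are connected. We
identify roots with coroots and normalize $\langle\alpha,\alpha\rangle=2$, so
that $\sum_\alpha\langle\alpha,\lambda\rangle^2=60\langle\lambda,\lambda\rangle$
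for every cocharacter $\lambda$. A \emph{root $\SL_2$} is a conjugate of the
homomorphism $\iota:\SL_2\rightarrow G$ attached to a root. The centralizer of
its image is $E_7$, and the centralizer of $\iota(-1)$ is
$\iota(\SL_2)\cdot E_7$. Let $Y\subset\PP\fg$ be the orbit of the line through
a root vector. It is a flag variety of dimension $57$, on which $G$ acts
faithfully.

Let $C=\PP^1$, let $\Gamma\subset\PGL_2$ be the icosahedral group, and let
$\tilde\Gamma\subset\SL_2$ be its preimage. We need the following facts about
Borovik's subgroup $(A_5\times S_6).2$ of $G$.~\cite{Borovik,CG} There is an
injective homomorphism $\rho:\Gamma\rightarrow G$ such that
\begin{itemize}
\item[(i)] the centralizer $Z$ of $\rho(\Gamma)$ is isomorphic to $S_6$;
\item[(ii)] some element of $G$ normalizes $\rho(\Gamma)$ and induces an outer
automorphism of it;
\item[(iii)] the elements of order $2$, $3$, $5$ in $\rho(\Gamma)$ have
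semisimple centralizers, of types $D_8$, $A_8$, $A_4A_4$ respectively.
\end{itemize}
For (ii) and (iii), see also \cite[\S1.10]{Lusztig}: up to conjugacy there is
only one homomorphism $A_5\rightarrow G$ with finite centralizer, and it has
these types.

For $c\in C$, the stabilizer $\Gamma_c$ is cyclic of order $e=1,2,3$ or $5$.
There is one orbit for each $e>1$; we call these three orbits \emph{special}
and the others \emph{free}. Let $G_c$ be the centralizer of $\rho(\Gamma_c)$.
It is connected and semisimple, and it contains $Z$.

\subsection{}\label{sec.stack}
The $\Gamma$-equivariant $G$-bundles on $C$ form a smooth algebraic stack. Let
$P_\rho$ be the trivial bundle with $\Gamma$ acting through $\rho$, and let
$\cP$ be the connected component that contains it. In particular, $\cP$ is
irreducible. The conjugacy class of the action of $\Gamma_c$ on the fiber at
$c$ is constant on $\cP$.

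The groups $H^i(C,\ad P_\rho)^\Gamma$ vanish by (i). Hence $\cP$ has dimension
zero, and for every $P\in\cP$ we may set
\[
\delta(P)=\dim H^0(C,\ad P)^\Gamma=\dim H^1(C,\ad P)^\Gamma .
\]
The isomorphism class of $P$ is a locally closed substack $B\!\Aut P$ of
codimension $\delta(P)$. It follows that $P_\rho$ is the only bundle with
$\delta=0$, and that it defines a dense open substack $BZ$.

Given a family of bundles in $\cP$, call a point of the base a \emph{jump} if
the fiber there is not isomorphic to $P_\rho$. Away from the jumps, the
isomorphisms with $P_\rho$ form a $Z$-torsor, which determines the family.

\subsection{}\label{sec.normal}
Let $P\in\cP$. By Grothendieck's theorem, its underlying bundle is induced from
$\cO(1)$ by a cocharacter $\lambda$ of $G$. Let $L$ be the centralizer of
$\lambda$. The automorphisms of this bundle that cover automorphisms of $C$
form a linear algebraic group with Levi subgroup $(\SL_2\times L)/\mu_2$, and
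every finite subgroup is conjugate into it under the unipotent radical. We may
therefore assume that $\tilde\Gamma$ acts by its natural action multiplied by a
homomorphism $\sigma:\tilde\Gamma\rightarrow L$ with $\sigma(-1)=\lambda(-1)$.
There are finitely many $\sigma$ up to conjugacy, so $\cP$ has only countably
many isomorphism classes.

Let $\fg(k)$ be the weight spaces of $\lambda$, so that
$\ad P=\bigoplus_k\fg(k)\otimes\cO(k)$. Let $\chi_k$ be the Euler
characteristic of the $\Gamma$-invariant cohomology of the $k$-th summand. We
claim that
\begin{equation}\label{weighted}
\sum_k k\,\chi_k=\langle\lambda,\lambda\rangle .
\end{equation}
Compute the left hand side by averaging traces over $\Gamma$. The identity
contributes $\frac{1}{60}\sum_k k(k+1)\dim\fg(k)=\langle\lambda,\lambda\rangle$.
By the holomorphic Lefschetz formula, an element $\gamma\neq 1$ contributes a
linear combination of numbers $\tr(\Ad s\circ\ad\lambda)$, where $s\in L$ gives
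the action of $\gamma$ on the fiber at a fixed point. The linear form
$X\mapsto\tr(\Ad s\circ\ad X)$ on $\fg^s$ vanishes on commutators. Since $s$ is
conjugate to $\rho(\gamma)$, the algebra $\fg^s$ is semisimple by (iii), and
the form is zero. This proves (\ref{weighted}).

\subsection{}\label{sec.codim1}
Now suppose $\delta(P)=1$. Then $\lambda\neq 0$, because a trivial bundle has
no $H^1$. The invariant sections of $\ad P$ are thus spanned by
$\lambda\in\fg(0)$, while the invariant part of $H^1$ comes from a single
summand, of index $-k$ say. The left hand side of (\ref{weighted}) equals $k$.
As $k=\langle\alpha,\lambda\rangle$ for some root $\alpha$, we obtain
\[
\langle\lambda,\lambda\rangle=k\leq\sqrt{2\langle\lambda,\lambda\rangle}.
\]
Therefore $\lambda$ is a root and $k=2$. Let $\iota$ be the corresponding root
$\SL_2$. Since $\tilde\Gamma$ is perfect, $\sigma$ takes values in $[L,L]=E_7$
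and commutes with $\iota$.

For $u\in\Af^1$, let $V_u$ be the $\SL_2$-equivariant extension of $\cO(1)$ by
$\cO(-1)$ whose class is $u$ times that of the Euler sequence. Extend the
structure group by $\iota$, and multiply the action of $\tilde\Gamma$ by
$\sigma$. This gives a family in $\cP$ with fiber $P$ at $u=0$. Its
Kodaira--Spencer class spans $\fg(-2)\otimes H^1(\cO(-2))$, so the family is
versal there. At $u=1$ the underlying bundle is trivial, and $\Gamma$ acts
through $\iota\sigma$. This fiber has $\delta=0$, so after a conjugation we
have $\rho=\iota\sigma$. In particular,
\begin{equation}\label{iota}
\rho(\gamma)\,\iota(a)\,\rho(\gamma)^{-1}=\iota(\gamma a\gamma^{-1})
\qquad(\gamma\in\Gamma,\ a\in\SL_2).
\end{equation}
Scaling the subbundle by $v$ and the quotient by $v^{-1}$ identifies $V_u$ with
$V_{v^2u}$. Hence the $Z$-torsor over $u\neq 0$ is trivialized by $\sqrt u$,
with monodromy $\iota(-1)$.

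\subsection{}\label{sec.class}
Let $\cT\subset Z$ be the set of involutions $t=\iota(-1)$, where $\iota$ is a
root $\SL_2$ satisfying (\ref{iota}). It is stable under conjugation by $Z$.
The element $t$ determines $\iota(\SL_2)$ as the factor of type $A_1$ in its
centralizer. Since $\Gamma$ has trivial centralizer in $\PGL_2$, it determines
$\iota$ itself, and for the same reason
\begin{equation}\label{centralizes}
\text{every element of $Z$ that commutes with $t$ centralizes $\iota(\SL_2)$.}
\end{equation}
Thus $t$ determines the family of \S\ref{sec.codim1}, which we denote by
$P^t_u$.

We claim that $\cT$, if not empty, is one of the two classes of odd involutions
of $S_6$. Suppose first that it contains a double transposition. Then it
contains three elements $t,t',tt'$ forming a four-group with the identity. In a
common maximal torus, $t=\alpha(-1)$ and $t'=\beta(-1)$ for roots $\alpha$ and
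$\beta$. By (\ref{centralizes}), $\langle\alpha,\beta\rangle$ is even, and so it
is zero. Then $\alpha+\beta$ has norm $4$ and is not congruent to a root modulo
twice the root lattice. Hence $tt'\notin\cT$, a contradiction.

Next, let $\cT'$ be the conjugate of $\cT$ by an element as in (ii). Every
automorphism of $S_6$ preserves the class of double transpositions, so $\cT'$
also consists of odd involutions. If $t\in\cT\cap\cT'$, then comparing the two
parametrizations of the factor $A_1$ gives an element of $\PGL_2$ that induces
an outer automorphism of $\Gamma$. There is no such element. Thus $\cT$ and
$\cT'$ are disjoint, and the claim follows.

We shall see in \S\ref{sec.covers} that $\cT$ is not empty. We then identify
$Z$ with $S_6$ in such a way that $\cT$ is the class of transpositions.

\subsection{}\label{sec.simple}
Consider a family over a smooth curve, with local coordinate $z$. Call a jump at
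$z=0$ \emph{simple} if the fiber has $\delta=1$ and the Kodaira--Spencer class
is nonzero. By versality and the scaling in \S\ref{sec.codim1}, the family is
then isomorphic to $P^t_z$ on a small disc, for some $t\in\cT$. This has three
consequences.
\begin{itemize}
\item[(a)] The monodromy around a simple jump lies in $\cT$.
\item[(b)] If two families have simple jumps at $0$, then every isomorphism
between them over the punctured disc extends over the disc. Indeed, by
\S\ref{sec.class} we may take both to be $P^t_z$ with the same $t$. The
isomorphism is then an element of $Z$ commuting with $t$, and it extends by
(\ref{centralizes}).
\item[(c)] If $p$ is the projection to the base, the sheaf
$(R^1p_*\ad)^\Gamma$ has length one at a simple jump. Indeed, the first order
coboundary $H^0\rightarrow H^1$ sends $\lambda$ to its bracket with the
Kodaira--Spencer class. That class has weight $-2$, so the bracket is nonzero.
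\end{itemize}

\section{Sextic Covers from Affine Grassmannians}

In this section we construct maps $\PP^1\rightarrow\cP$ by modifying a bundle at
finitely many points of $C$, and show that they give a birational model of
$H_{6,g}$.

\subsection{}\label{sec.standard}
Let $c\in C$ have stabilizer of order $e$, and choose a local coordinate $w$ at
$c$ on which $\Gamma_c$ acts by a character. Let
$\Gr=G(\!(w)\!)/G[[w]]$ be the affine Grassmannian, with base point $o$. The
group $\Gamma_c$ acts on everything through $\rho$ and its action on $w$. Put
\[
K=G[[w]]^{\Gamma_c}=G_c\ltimes K^+,\qquad \fk=\mathrm{Lie}\,K,\qquad
\fL=\fg(\!(w)\!)^{\Gamma_c},
\]
where $K^+$ is pro-unipotent. Let $\fg_i$ be the eigenspace of $\Gamma_c$ for
which $\fg_iw^{-i}\subset\fL$. It depends only on $i$ modulo $e$, and
$\fg_0=\mathrm{Lie}\,G_c$. For $e=2,3,5$, the remaining eigenspaces are the
familiar representations of $G_c$ of dimensions $128$, $84$ and $5\cdot 10$.

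Let $j=1$ if $e=1$, and let $0<j<e$ otherwise. Choose a maximal torus of $G_c$
and a root $\alpha$ of $G$ whose root vector $x$ lies in $\fg_j$. Complete $x$
to an $\mathfrak{sl}_2$-triple $(x,h,y)$. Then $(xw^{-j},h,yw^j)$ generates a
subgroup $\Sigma\cong\SL_2$ of $G(\!(w)\!)^{\Gamma_c}$, which meets $K$ in a
Borel subgroup. The orbit $\ell=\Sigma\cdot o$ is a projective line,
parametrized by
\begin{equation}\label{phi}
\phi_0:\PP^1\rightarrow\Gr^{\Gamma_c},\qquad
\phi_0(z)=\exp(z^{-1}xw^{-j})\cdot o,\qquad \phi_0(\infty)=o.
\end{equation}
We call the $K$-translates of $\phi_0$ \emph{standard maps} of degree $j$, and
their images \emph{standard curves}. They form homogeneous varieties $S_c$ and
$S'_c$ for a finite dimensional quotient of $K$. These do not depend on $w$,
since a change of coordinate multiplies $xw^{-j}$ by an invariant unit, which
can be undone by the coroot $\alpha$. Every reparametrization of $\phi_0$ is
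induced by an element of $\Sigma$. In particular, $S_c\rightarrow S'_c$ is an
$\Aff$-torsor.

The stabilizer of $\ell$ in $G_c$ is the stabilizer of the line $\CC x$, which
is a parabolic subgroup. If $U$ is the unipotent radical of an opposite
parabolic, then $UK^+$ has a dense orbit on $S'_c$. Hence $S'_c$ is rational.
No simple factor of $G_c$ fixes the line $\CC x$, so only central elements of
$G_c$ act trivially on $S'_c$. Since $Z$ has trivial center, it acts faithfully
on $S'_c$.

\subsection{}\label{sec.count}
There are $56$ roots $\beta$ with $\langle\alpha,\beta\rangle=1$. Let $n_i$ be
the number of those whose root vector lies in $\fg_i$. For $e>1$, we claim that
\begin{equation}\label{ni}
n_0=n_j=\frac{60}{e}-2,\qquad n_i=\frac{60}{e}\quad\text{for }
i\not\equiv 0,j\pmod e.
\end{equation}
The involution $\beta\mapsto\alpha-\beta$ gives $n_i=n_{j-i}$, which settles the
case $e=2$. For $e=3,5$, we use that $h$ has trace zero on $\fg_i$, because
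$G_c$ is semisimple. This reads
\[
n_i-n_{-i}+2\delta_{i,j}-2\delta_{i,-j}=0,
\]
with indices modulo $e$. Together with $n_{-i}=n_{i+j}$, it shows that
$n_0=n_j$ and that all other $n_i$ equal $n_0+2$. Since $\sum_in_i=56$, we
obtain (\ref{ni}).

\subsection{}\label{sec.tangent}
Let $\Theta$ be the $\Gamma_c$-invariant part of the pullback by $\phi_0$ of the
tangent bundle of $\Gr$. It is the $\Sigma$-homogeneous bundle on $\ell$ with
fiber $\fL/\fk$ at $o$. To compute it, decompose $\fL$ under $\Sigma$. Besides
trivial representations, there are doublets and triplets
\[
\big(x_\beta w^{-i},\,[y,x_\beta]w^{j-i}\big)\quad\text{for }
\langle\alpha,\beta\rangle=1,\ x_\beta\in\fg_i,
\qquad
\big(xw^{-j-i},\,hw^{-i},\,yw^{j-i}\big)\quad\text{for }e\mid i.
\]
A summand contained in $\fk$ contributes nothing to $\Theta$, and a summand
meeting $\fk$ only in zero contributes a trivial bundle. The remaining summands
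are these:
\begin{itemize}
\item each doublet with $1\leq i\leq j$ contributes $\cO(1)$;
\item the triplet with $i=0$ contributes $\cO(2)$;
\item if $e=1$, the triplet with $i=1$ contributes $\cO(1)^{\oplus 2}$.
\end{itemize}
By (\ref{ni}) for $e>1$, and directly for $e=1$, we get
\begin{equation}\label{h0}
\dim H^0(\PP^1,\Theta(-\infty))=60j/e .
\end{equation}

The tangent space of $S_c$ at $\phi_0$ is the image of $\fk$ in this space of
sections. In the first two cases, the summand is itself the space of sections
of the bundle that it contributes, and the sections vanishing at $o$ are its
elements in $\fk$. Therefore, for $e>1$, the tangent space is all of
$H^0(\Theta(-\infty))$.

For $e=1$, the third case accounts for two dimensions. One is spanned by
$y\in\fk$. Moving the point $c$, that is, translating $w$, gives the section
$z^{-1}xw^{-2}$. These two sections are independent: after applying
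$\Ad\exp(-z^{-1}xw^{-1})$, only the first has a component along $hw^{-1}$.
Thus $\dim S_c=59$, and the motion of $c$ supplies the last direction in
(\ref{h0}). In this case $S'_c$ has dimension $57$ and contains
$G\cdot\ell\cong Y$, so
\begin{equation}\label{Y}
S'_c=Y\qquad\text{when }e=1.
\end{equation}

\subsection{}\label{sec.X}
Fix integers $n\geq 0$ and $0\leq j_e<e$ for $e=2,3,5$, not all zero, and put
\begin{equation}\label{b}
b=60n+30j_2+20j_3+12j_5 .
\end{equation}
Every even $b\geq 60$ has a unique such expression. Indeed, the $j_e$ are
determined by $b$ modulo $60$, and their total contribution is at most $118$.
Let $m$ be $n$ plus the number of nonzero $j_e$.

On the formal disc at $c$, any $P\in\cP$ is equivariantly isomorphic to
$P_\rho$, by an isomorphism unique up to $K$. So it makes sense to speak of
standard maps into the Grassmannian of modifications of $P$ at $c$. Let $\cX$
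be the stack of the following data:
\begin{itemize}
\item a bundle $P\in\cP$;
\item a set $D\subset C$, which is the union of $n$ distinct free orbits and of
the special orbits with $j_e\neq 0$;
\item a $\Gamma$-equivariant collection of standard maps $\phi_c$ for $c\in D$,
of degree $1$ on the free orbits and of degree $j_e$ on the special ones.
\end{itemize}
The morphism $\cX\rightarrow\cP$ is representable and smooth, with irreducible
fibers. Hence $\cX$ is smooth and irreducible. Let $N$ be the fiber over
$P_\rho$, so that $[N/Z]$ is a dense open substack of $\cX$. Let $N'$ be defined
like $N$, with standard curves in place of standard maps.

For a point of $\cX$ and $z\in\PP^1$, let $P_z$ be the modification of $P$ by
$\phi_c(z)$ at all $c\in D$. By Beauville--Laszlo gluing \cite{BL}, the $P_z$
form an equivariant bundle $\cE$ on $\PP^1\times C$, which varies algebraically
with the point of $\cX$. Since $P_\infty=P$, all $P_z$ lie in $\cP$.

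\subsection{}\label{sec.KS}
Let $\nu\in N$, and let $A=\ad\cE_\nu$. The bundle $\cE_\nu$ is identified with
the pullback of $P_\rho$ along $\{\infty\}\times C$ and away from
$\PP^1\times D$. This gives an exact sequence
\[
0\rightarrow A\rightarrow\fg\otimes\cO(*(\PP^1\times D))\rightarrow
\bigoplus_{c\in D}\phi_c^*T_{\Gr}\rightarrow 0 .
\]
After a twist by $-\{\infty\}\times C$, the middle term has no cohomology. So
$H^1(A(-\infty))^\Gamma$ is the sum, over the orbits in $D$, of the spaces in
(\ref{h0}). Under this identification, the Kodaira--Spencer map of the family
over $N$ records the variation of the $\phi_c$. By \S\ref{sec.tangent},
\begin{equation}\label{KS}
T_\nu N\cong H^1(A(-\infty))^\Gamma,\quad\text{and both have dimension }b.
\end{equation}

For a finite set $I\subset\Af^1$, the group $H^2(A(-\infty-I))$ is dual to the
space of sections of $A\otimes\cO(|I|-1,-2)$. This space is zero, because $A$ is
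trivial on a general line $\{z\}\times C$. Hence the restriction map from
(\ref{KS}) to $\bigoplus_{z\in I}H^1(\ad P_z)^\Gamma$ is onto. In other words,
\begin{equation}\label{smooth}
N\rightarrow\cP^I,\quad\nu\mapsto(P_z)_{z\in I},\quad\text{is smooth.}
\end{equation}

\subsection{}\label{sec.covers}
By (\ref{smooth}), the morphism $N\times\Af^1\rightarrow\cP$ is smooth. The
locus where $\delta\geq 2$ therefore has codimension at least two, and it does
not dominate $N$. The locus where $\delta=1$ is a smooth divisor or is empty. It
is quasi-finite over $N$, because $\infty$ is never a jump, and so it is
\'etale over a dense open subset of $N$. Consequently, the set $N^\circ$ of
$\nu$ for which all jumps of $z\mapsto P_z$ are simple is open and dense. It is
also stable under $Z$.

Let $\nu\in N^\circ$, and let $p$ be the projection to $\PP^1$. The sheaf
$(p_*A)^\Gamma$ is torsion free and generically zero, hence zero. So
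(\ref{KS}) says that the torsion sheaf $(R^1p_*A)^\Gamma$ has length $b$. By
\S\ref{sec.simple}(c), there are exactly $b$ jumps. In particular $\cT$ is not
empty, as promised. We obtain an $S_6$-torsor on the complement of $b$ points of
$\PP^1$, trivialized at $\infty$, whose local monodromies are transpositions.

The monodromy group of this torsor is a subgroup of $Z$ that is locally constant
on $N^\circ$, hence constant. The action of $Z$ on $N^\circ$ changes the
trivialization at $\infty$, and so conjugates this subgroup. It is therefore
normal. As it contains a transposition, it is all of $S_6$. Thus $\nu$ defines a
connected, simply branched cover of degree six and genus $g=b/2-5$.

\subsection{}\label{sec.birational}
We claim that the resulting morphism
\begin{equation}\label{birational}
N^\circ/Z\rightarrow H_{6,g}\quad\text{is birational.}
\end{equation}
To see that it is dominant, apply (\ref{smooth}) to the set $I$ of jumps of some
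$\nu\in N^\circ$. It shows that these $b$ points move independently as $\nu$
varies. Since $H_{6,g}$ is irreducible and is finite over the space of branch
divisors, dominance follows.

To see that it is injective, suppose $\nu$ and $\nu'$ give isomorphic covers.
After acting by $Z$, we may assume that the isomorphism respects the
trivializations at $\infty$. It gives an isomorphism
$\cE_\nu\cong\cE_{\nu'}$ away from the jumps, which extends over them by
\S\ref{sec.simple}(b). Both bundles are trivialized over
$\PP^1\times(C\setminus(D\cup D'))$, where the isomorphism becomes a map to $G$.
As $G$ is affine, this map is constant along $\PP^1$, and it equals $1$ at
$z=\infty$. Hence the two bundles are the same modification of $P_\rho$, and
$\nu=\nu'$. This proves (\ref{birational}).

\section{Rationality}

For a field $F\supset\CC$, a $Z$-torsor $T$ over $F$ and a quasi-projective
$Z$-variety $X$, we write ${}^TX=(T\times X)/Z$ for the twisted form of $X$
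over $F$.

\subsection{}\label{sec.split}
Write $\CC(C)^\Gamma=\CC(s)$. The $\Gamma$-torsor $\CC(C)/\CC(s)$ and the
$Z$-torsor $T$ together define a $(\Gamma\times Z)$-torsor over $F(s)$. Let
$\xi_T$ be the induced $G$-torsor. We claim that
\begin{equation}\label{xi}
\xi_T\text{ is trivial for every }T.
\end{equation}
If $T$ is trivial, then $\xi_T$ is defined over $\CC(s)$, and (\ref{xi}) is
Steinberg's theorem.~\cite{Steinberg} We reduce to this case using the theorem
of Raghunathan and Ramanathan: over a field $k$ of characteristic zero, every
torsor on $\Af^1_k$ under a connected reductive group is pulled back from
$k$.~\cite{RR}

The torsor $T$ is given by the roots of a monic separable sextic $f_0$ over $F$.
Choose a general monic sextic $f_1$ over $\CC$. The line $(1-z)f_0+zf_1$ meets
the discriminant transversally at smooth points. It therefore defines a
$Z$-torsor on the complement of a finite subscheme of $\Af^1_F$, whose inertia
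groups are generated by transpositions. The fiber is $T$ at $z=0$ and is trivial
at $z=1$. As above, we get a $G$-torsor on an open subset of $\Af^1_k$, where
$k=F(s)$. It suffices to extend it to $\Af^1_k$, and by \cite{BL} this can be
done on the completion $k'(\!(u)\!)$ at each missing point.

Let $t=\iota(-1)\in\cT$ generate the inertia group there. Our
$(\Gamma\times Z)$-torsor is given by the product of two homomorphisms from the
Galois group of $k'(\!(u)\!)$. One is unramified, with values in the centralizer
of $t$ in $\Gamma\times Z$. The other is the character of $\sqrt u$, with values
in $\{1,t\}$. By (\ref{iota}) and (\ref{centralizes}), the first twists
$\iota(\SL_2)$ only through $\Gamma\subset\PGL_2$. This form of $\SL_2$ is
defined over $\CC(s)$, and so it is split by Tsen's theorem. Our $G$-torsor is
thus obtained from an unramified one by twisting with a torsor under a split
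$\SL_2$. The latter torsor is trivial. Hence the $G$-torsor is isomorphic to an
unramified one, and it extends. This proves (\ref{xi}).

\subsection{}\label{sec.twist}
We deduce that
\begin{equation}\label{twist}
{}^TN'\text{ is rational over }F\text{ for every }T.
\end{equation}
Let $C^\circ$ be the union of the free orbits and $W=(C^\circ\times Y)/\Gamma$.
By (\ref{Y}), $N'$ is an open subset of the product of $\Sym^nW$ and of one
variety $S'_c$ for each special orbit in $D$. We treat the factors separately.

The generic fiber of ${}^TW$ over $C^\circ/\Gamma$ is the twist of $Y$ by
$\xi_T$. By (\ref{xi}), it is $Y_{F(s)}$. So ${}^TW$ is rational over $F$, and
the same holds for its symmetric powers.~\cite{Mattuck}

Now let $c$ lie in a special orbit, and let $\cB$ be the variety of Borel
subgroups of $G$. By (\ref{xi}), the twist of $\cB$ by $\xi_T$ has a rational
point. Such a point is a $\Gamma$-equivariant rational map
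$C_F\dashrightarrow{}^T\cB$, which is necessarily a morphism. Its value at $c$
is an $F$-point of ${}^T(\cB^{\Gamma_c})$. The fixed locus $\cB^{\Gamma_c}$ is a
disjoint union of copies of the full flag variety of $G_c$. Hence the
$G_c$-torsor induced by $T$ reduces to a Borel subgroup, and is trivial. Since
$Z$ acts on $S'_c$ through $G_c$, we get ${}^TS'_c\cong(S'_c)_F$, which is
rational by \S\ref{sec.standard}. This proves (\ref{twist}).

\subsection{}\label{sec.proof1}
Let $Z$ act on $\PP^4$ through its standard representation. The quotient
$\PP^4/Z$ is a weighted projective space, so its function field $F$ is purely
transcendental. The generic fiber of $(N'\times\PP^4)/Z$ over $\PP^4/Z$ is a
twisted form of $N'$. Hence $(N'\times\PP^4)/Z$ is rational by (\ref{twist}).
On the other hand, $Z$ acts faithfully on $N'$ by \S\ref{sec.standard}. The
no-name lemma now shows that
\begin{equation}\label{level}
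(N'/Z)\times\Af^4\text{ is rational.}
\end{equation}

Let $E$ be the function field of $N'/Z$. The $m$ orbits in $D$ define an \'etale
$E$-algebra $E'$ of degree $m$. Over $E'$ we have the standard curves with their
base points, and a pointed curve of genus zero is isomorphic to
$(\PP^1,\infty)$. So the generic fiber of $N/Z\rightarrow N'/Z$, which consists
of the based parametrizations of these curves, is the Weil restriction
$R_{E'/E}\Aff$. Together with (\ref{birational}), this gives
\[
H_{6,g}\sim(N'/Z)\times\Af^{2m}.
\]
If $g\geq 26$, then $b=2g+10$ exceeds $60$. It has an expression (\ref{b}), in
which necessarily $m\geq 2$. Therefore (\ref{level}) proves (\ref{main1}).

\subsection{}\label{sec.action}
From here on, $g$ is even and at least $116$. Then $b\equiv 2\pmod 4$ and
$b\geq 242$, so that
\[
j_2=1,\qquad n\geq 3,\qquad m\geq 4.
\]
Divide $D$ into two blocks: $D_1$ is the special orbit with $e=2$, and $D_2$ is
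the rest. For a point of $\cX$ and $(z_1,z_2)\in\PP^1\times\PP^1$, let
$P_{z_1,z_2}$ be the modification of $P$ by $\phi_c(z_i)$ at all $c\in D_i$,
$i=1,2$.

The group $\cG=\PGL_2\times\PGL_2$ acts on $\cX$ on the right. Namely,
$(g_1,g_2)$ replaces $P$ by $P_{g_1\infty,g_2\infty}$, and replaces $\phi_c$ by
$\phi_c\circ g_i$ for $c\in D_i$. The new maps are standard for the new bundle,
because every reparametrization of (\ref{phi}) is induced by an element of
$\Sigma$. The subgroup $\Aff^2$ leaves $P$ unchanged and only reparametrizes the
curves. The diagonal $\PGL_2$ pulls back $\cE$ along automorphisms of $\PP^1$.
Under (\ref{birational}), it therefore induces the usual action on $H_{6,g}$.

\subsection{}\label{sec.free}
We claim that a general point of the stack $[\cX/\cG]$ has no automorphisms.

Let $\cX_0\subset\cX$ be the locus of points that have a nontrivial automorphism
in $[\cX/\Aff^2]$. Such an automorphism is a pair $(r,a)$, where $r\in\Aff^2$,
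and $a\in\Aut P$ carries each $\phi_c$ to its reparametrization by $r$. Here
$a\neq 1$, since $a=1$ would force $r=1$. Fix $P$ and $a$. At a general point of
$C$, the value of $a$ is nontrivial and acts nontrivially on $Y$. So preserving
a standard curve at a free orbit is a nontrivial closed condition on the orbit
and the curve. It follows that the configurations preserved by $a$ have
codimension at least $n$ in the fiber of $\cX$ over $P$. Now $a$ varies in a
group of dimension $\delta(P)$, while $P$ has codimension $\delta(P)$ in $\cP$,
and there are countably many $P$. Therefore $\cX_0$ has codimension at least
$n$.

Every element of $\cG$ is conjugate into the Borel subgroup $\Aff^2$. Hence a
point with a nontrivial automorphism in $[\cX/\cG]$ lies in $\cX_0\cdot\cG$. As
$\cX_0$ is stable under $\Aff^2$, this locus has codimension at least $n-2>0$.
The claim follows.

\subsection{}\label{sec.conic}
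By \S\ref{sec.free}, the stack $[\cX/\cG]$ has a dense open substack $M$ which
is a variety. Let $\kappa$ be its function field. The generic fiber of $\cX$
over $M$ is a $\cG$-torsor, so it has the form
$\Isom(\PP^1,Q_1)\times\Isom(\PP^1,Q_2)$ for two conics $Q_1,Q_2$ over $\kappa$.
Taking quotients, and comparing function fields, we have
\begin{equation}\label{two}
N/(Z\times\Aff^2)\sim Q_1\times Q_2,\qquad
H_{6,g}/\PGL_2\sim\Isom(Q_1,Q_2).
\end{equation}
We claim that $Q_1\cong\PP^1_\kappa$.

The morphism $\cX\rightarrow\cP$ is invariant under $\Aff^2$, so it descends to
a morphism $Q_1\times Q_2\rightarrow\cP$. Over an algebraic closure of $\kappa$,
this is the family $P_{z_1,z_2}$ of a general point of $N$. Away from the jumps
we have a $Z$-torsor, and its sign is a double cover. The normalization of
$Q_1\times Q_2$ in this double cover is finite and flat. It gives a line bundle
$\cL$, defined over $\kappa$, whose square is the class of the branch curve.

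On the line $z_2=\infty$, the family is the one that \S\ref{sec.X} attaches to
the block $D_1$ alone. By \S\ref{sec.covers}, it has $30$ jumps, all simple and
with odd monodromy. In the same way, there are $b-30$ such jumps on the line
$z_1=\infty$. Hence $\cL$ has bidegree
\[
\big(15,\ (b-30)/2\big).
\]
The second entry is even. Tensoring $\cL$ with a power of the canonical bundle
of $Q_2$, we obtain a line bundle of bidegree $(15,0)$. It is the pullback of a
line bundle of degree $15$ on $Q_1$. A conic with a line bundle of odd degree is
split, which proves the claim.

Evaluation at $\infty$ makes $\Isom(\PP^1,Q_2)$ an $\Aff$-torsor over $Q_2$, and
such a torsor is generically trivial. So the two varieties in (\ref{two}) are
birational to $Q_2\times\Af^1$ and to $Q_2\times\Af^2$ respectively. Therefore
\begin{equation}\label{cancel}
H_{6,g}/\PGL_2\sim\big(N/(Z\times\Aff^2)\big)\times\Af^1 .
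\end{equation}

\subsection{}\label{sec.proof2}
In the notation of \S\ref{sec.proof1}, the two blocks give a decomposition
$E'=E\times E''$, where $E''$ has degree $m-1$. The generic fiber of
$N/(Z\times\Aff^2)$ over $N'/Z$ is then $(R_{E''/E}\Aff)/\Aff$. Write the points
of the Weil restriction as maps $z\mapsto pz+q$ with $p,q\in E''$. A general
orbit of $\Aff$ contains exactly one of them with $\tr p=1$ and $\tr q=0$. So
this fiber is rational of dimension $2m-4$, and (\ref{cancel}) becomes
\[
H_{6,g}/\PGL_2\sim(N'/Z)\times\Af^{2m-3}.
\]
Since $m\geq 4$, this variety is rational by (\ref{level}).

Finally, a simply branched cover of degree six has monodromy group $S_6$, and so
it has no intermediate covers. If the curve had a second, inequivalent map of
degree six to $\PP^1$, it would be birational to a curve of bidegree $(6,6)$ on
$\PP^1\times\PP^1$, and its genus would be at most $25$. Hence
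$H_{6,g}/\PGL_2\rightarrow M^1_{g,6}$ is birational. This completes the proof of
(\ref{main2}).

\subsection{}\label{sec.odd}
The parity of $g$ is used in an essential way in \S\ref{sec.conic}. If $g$ is
odd, then $j_2=0$, and any block of orbits accounts for a number of branch
points divisible by four. The line bundle $\cL$ then has even degree on both
factors and gives no information about the conics. For odd $g\geq 27$, statement
(\ref{main1}) shows that $M^1_{g,6}$ is unirational, and that it is the base of
a generic $\PGL_2$-torsor with rational total space. We do not know whether it
is rational.

\end{document}
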